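\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Gh}{\widehat{\mathbb{G}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\Obar}{\overline{\mathcal{O}}{}^{\mathrm{top}}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Shb}{\overline{\mathrm{Sh}}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Taf}{\mathrm{Taf}}
\newcommand{\TAF}{\mathrm{TAF}}
\newcommand{\Log}{\mathsf{Log}}
\newcommand{\Filt}{\mathsf{Filt}}
\newcommand{\Fr}{\mathsf{Fr}}
\newcommand{\Real}{\mathrm{Real}}
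\newcommand{\sma}{\wedge}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Cts}{Cts}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\title{On the compactification of topological automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Behrens--Lawson sheaf of $E_\infty$-rings over the toroidal compactifications of the Shimura stacks of type $U(1,n-1)$, at every height $n$ and every split prime, using small $K(1)$-local cell presentations near the boundary. For $n\ge 4$, we also show that the extension, with its filtration by order of pole, is unique up to contractible choice.
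\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper adds the cusps to the theory of topological automorphic forms. The model for doing so is the theory of topological modular forms. Goerss, Hopkins and Miller built their sheaf of $E_\infty$-rings on the \emph{compactified} moduli stack of elliptic curves \cite{Beh}, and much depends on the extra point. The passage from $\mathrm{TMF}$ to $\mathrm{Tmf}$
\begin{enumerate}
\item makes the homotopy groups finitely generated, and
\item imposes holomorphy at the cusp, which leads to the connective spectrum $\mathrm{tmf}$ and to topological cusp forms.
\end{enumerate}

Behrens and Lawson \cite{BL} generalized $\mathrm{TMF}$ to height $n$ by replacing the modular curve with a Shimura stack of type $U(1,n-1)$. Their sheaf comes from a theorem of Lurie whose input is a $p$-divisible group. At the boundary of a compactification the universal abelian scheme degenerates, its torsion is no longer a $p$-divisible group, and that theorem does not apply. This leaves the problem of constructing the analogue of $\mathrm{Tmf}$. The closest earlier work is the following.
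\begin{enumerate}
\item For \emph{modular curves}, which essentially account for the case $n=2$, Hill and Lawson \cite{HL16} extended the sheaf over the cusps at all levels, functorially for log \'etale maps. They use that a neighborhood of a cusp is realized by Tate $K$-theory.
\item For \emph{compact} Shimura stacks there is nothing to extend. Examples at height 2 are computed in \cite{HL10}.
\item For a \emph{Picard modular surface}, where $n=3$, von Bodecker and Thyssen \cite{vBT} construct explicit homology theories from a family of curves.
\end{enumerate}
To our knowledge, no extension of the sheaf over the boundary was known for any $n\ge3$. In that range the boundary consists of abelian varieties of dimension $n-2$. It has no affine neighborhood, and there is no ready-made spectrum to take the place of Tate $K$-theory.

Our starting point is the presentation of $L_{K(1)}\mathrm{tmf}$ due to Hopkins \cite{Hop} (see also \cite{Lau}), in the form in which Culver and VanKoughnett \cite{CV} use it to compute co-operations. One writes a $\theta$-algebra by generators and relations of the shape $\theta(f)=h(f)$, proves that the relations define a pro-free map, and attaches one $E_\infty$-cell for each. We apply this to the ordinary locus of the compactified Shimura stack, which contains the whole boundary.

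Some notation is needed to state the results. Let $F$ be an imaginary quadratic field in which $p=u\bar u$ splits. Fix an isotropic hermitian space over $F$ of signature $(1,n-1)$, where $n\geq 2$, with similitude group $GU$; isotropy is automatic if $n\ge3$. These data give exactly the noncompact cases of \cite{BL}. For a compact open subgroup $K\subset GU(\mathbb{A}^{p,\infty})$, let $X_K$ be the $p$-completion of the Shimura stack, and let $\Otop$ be the Behrens--Lawson sheaf, with global sections $\TAF(K)$. Let $\Xb_K$ be the $p$-completed toroidal compactification, with boundary $D$. The $u$-part of the formal group of the universal semi-abelian scheme is a one-dimensional formal group $\Gh$ on $\Xb_K$. We write $\omega$ for its cotangent line.

\begin{thmalph}\label{thmA}
For every $n$, every split prime $p$, and every $K$, there is a sheaf $\Obar$ of $p$-complete $E_\infty$-rings on the \'etale site of $\Xb_K$ with the following properties.
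\begin{enumerate}
\item Its restriction to $X_K$ is $\Otop$.
\item It is even and weakly periodic, with $\pi_{2j}\Obar=\omega^j$ and formal group $\Gh$.
\item It is the term $Z=0$ of a multiplicative filtration $\Obar(Z)$, indexed by the divisors $Z$ supported on $D$, with $\pi_{2j}\Obar(Z)=\omega^j(Z)$.
\end{enumerate}
These data are coherently functorial for changes of level, for the Hecke action of $GU(\mathbb{A}^{p,\infty})$, and for the action of $\Z_p^\times$ by Adams operations.
\end{thmalph}

We write $\Taf(K)$ for the global sections of $\Obar$. The global sections of $\Obar(-D)$ form a spectrum of cusp forms. The map $\Taf(K)\to\TAF(K)$ has $K(1)$-local fiber. For neat $K$, the homotopy groups of $\Taf(K)$ are finitely generated over $\Z_p$, and those of $\TAF(K)$ are not (Corollary \ref{cor:finite} and Remark \ref{rmk:infinite}).

The same cell presentations let us describe all possible extensions. By a \emph{filtered extension} of $\Otop$ we mean a filtered sheaf together with compatible identifications as in (1)--(3). The answer resembles the Koecher principle for automorphic forms: in high dimension, the interior determines what happens at the boundary.

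\begin{thmalph}\label{thmB}
The space of filtered extensions of $\Otop$ to $\Xb_K$ is contractible if $n\ge4$. It is discrete if $n=3$, and then it is infinite when $K$ is neat. It is connected if $n=2$.
\end{thmalph}

To see how the proof goes, consider first the cusp of a modular curve. The local model is $\Z_p[q]$ with Frobenius lift $\varphi(q)=q^p$, and it is realized by the monoid algebra $KU[q]$. This spectrum has two further pieces of structure: a filtration by powers of $q$, and a map
\[ KU[q]\to KU[q^{1/p^\infty}] \]
to a ring that depends only on the perfection of $\F_p[q]$. For $n\geq 3$ we cannot count on monomial coordinates, but both structures still make sense. We call a map of the second kind a \emph{framing}.

A cell presentation shows that filtered realizations exist locally. It also shows that maps between them are governed by a single Artin--Schreier operator $\Phi-1$. The mapping spaces have nonzero $\pi_1$ and $\pi_2$ in general, so the local realizations do not glue automatically. However, the kernel and cokernel of $\Phi-1$ do not change under perfection. It follows that \emph{framed} realizations are rigid (Theorem \ref{thm:rigid}), and so they glue. On the ordinary part of the interior, Lurie's sheaf has a framing given by the Serre--Tate canonical lift, and this identifies it with ours.

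Several ingredients are borrowed. The two-term complex in Section \ref{sec:cells} is a graded form of the $\theta$-algebra cohomology of Goerss and Hopkins \cite{GH}, which is applied to smooth $\theta$-algebras in \cite{Beh,LN,Szy}. The condition we place on Frobenius lifts is Mochizuki's ordinarity \cite{Moc}. The use of logarithmic structure at the cusps follows \cite{HL16}, and spherical Witt vectors are due to Lurie \cite{Ell}.

\subsection{Outline of the paper}

Section \ref{sec:log} introduces filtered $E_\infty$-rings and the log $\theta$-algebras that approximate them. In Section \ref{sec:cells} we realize a log $\theta$-algebra by a small cell complex and compute maps out of it. Section \ref{sec:frames} proves that framed realizations are rigid.

In Section \ref{sec:lurie} we extend Lurie's sheaf over an ordinary boundary in a general setting. Section \ref{sec:taf} checks the hypotheses for Shimura stacks and proves Theorem \ref{thmA}. Theorem \ref{thmB} is proved in Section \ref{sec:unique}. An appendix records the facts about $\theta$-algebras and perfections that we use.

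\subsection{Notation and conventions}

\textit{Spectra, smash products, polynomial rings, tensor products and modules of differentials are $p$-completed unless we say otherwise. Graded objects are completed one weight at a time.} In addition:
\begin{itemize}
\item $KU$ is $p$-complete complex $K$-theory, so all our $KU$-modules are $K(1)$-local. A $KU$-algebra is always an $E_\infty$-algebra. It is \emph{flat} if its homotopy is even and $p$-torsion-free.
\item We write $\varphi(x)=x^p+p\theta(x)$ for the Frobenius lift of a $\theta$-algebra.
\item $\TT(x)$ and $\PP(x)$ are the free $\theta$-algebra and the free $KU$-algebra on a list $x$ of generators of degree zero.
\item $A_\perf$ is the colimit of $A/p$ along Frobenius.
\item $\Gamma=\mu\times g^{\Z}$ is the dense subgroup of $\Z_p^\times$ generated by the roots of unity $\mu$ and by $g=1+2p$. We regard it as a discrete group.
\end{itemize}

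\begin{rmk}[Scope]
The prime $2$ and non-neat levels are allowed throughout. The requirements that $p$ split in $F$ and that everything be $p$-complete are part of the definition of $\TAF$. Theorem \ref{thmB} concerns filtered extensions, and we make no claim about the uniqueness of the unfiltered sheaf.
\end{rmk}

\section{Filtered rings and log \texorpdfstring{$\theta$}{theta}-algebras}\label{sec:log}

We keep track of a boundary divisor by means of the filtration by order of pole. This section sets up that language, first in topology and then in algebra.

\subsection{Filtered rings}

An \emph{$r$-filtered ring} is a lax symmetric monoidal functor $a\mapsto R(a)$ from the partially ordered group $\Z^r$ to spectra. Equivalently, it is a $\Z^r$-graded $E_\infty$-algebra over
\[ S[t]=S[t_1,\dots,t_r]=\Sigma^\infty_+\N^r, \]
where the weight of $t_i$ is the $i$th basis vector (cf.\ \cite[\S3]{Rot}). A filtered ring in which every $t_i$ is invertible is the same thing as an $E_\infty$-ring.

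A homomorphism $e\colon\N^r\to\N^{r'}$ gives a restriction functor $(e^*R')(a)=R'(ea)$. Let $\Filt$ be the $\infty$-category of pairs $(r,R)$ with $R$ an $r$-filtered $KU$-algebra, where a morphism is a pair $(e,\,R\to e^*R')$. For such an $R$, the ring $\pi_0R=\bigoplus_a\pi_0R(a)$ is a graded $\theta$-algebra over $\Z_p[t]$. Here $\theta$ multiplies weights by $p$, and $\theta(t_i)=0$.

\subsection{Log \texorpdfstring{$\theta$}{theta}-algebras}

\begin{defn}\label{defn:log}
A \textbf{log $\theta$-algebra} is a $p$-complete, $p$-torsion-free ring $A$, with a Frobenius lift $\varphi$ and effective principal divisors $D_1,\dots,D_r$, satisfying two conditions.
\begin{enumerate}
\item $\varphi^*D_i=pD_i$ for all $i$.
\item $A$ admits \textbf{coordinates}: there are a subset $J\subset\{1,\dots,r\}$, equations $q_i$ for the $D_i$ with $q_i=1$ for $i\notin J$, and elements $z_1,\dots,z_m$, such that
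\[ \F_p[q_i\ (i\in J),\,z_1,\dots,z_m]\to A/p \]
is ind-\'etale.
\end{enumerate}
A morphism is a pair $(f,e)$, consisting of a $\theta$-algebra map $f\colon A\to A'$ and a homomorphism $e\colon \N^r\to\N^{r'}$, such that $f^*(a\cdot D)=(ea)\cdot D'$ for $a\in\N^r$.
\end{defn}

The coordinates are not part of the structure. Since $q_i$ is a nonzerodivisor modulo $p$, condition (1) says that $\varphi(q_i)=q_i^pv_i$ with $v_i\equiv1$ mod $p$. It follows that the \emph{Rees algebra}
\[ \cA=\bigoplus_{a\in\Z^r}A\,q^{-a}t^a \]
is a graded $\theta$-algebra over $\Z_p[t]$, with $\varphi(t_i)=t_i^p$. It is functorial in $A$.

Choose coordinates, and put $s_i=q_it_i^{-1}$ for $i\in J$. Then $\cA$ is the Laurent polynomial ring over $A$ on the elements
\begin{equation}\label{eq:units}
s_i\quad(i\in J),\qquad t_i\quad(i\notin J).
\end{equation}
Write $x=(x_1,\dots,x_d)$ for the list formed by the $s_i$ and the $z_j$, and let $w_i$ be the weight of $x_i$. The map $\Z_p[t,x]\to\cA$ is obtained by inverting the elements \eqref{eq:units}, and then extending the weight zero part along $\Z_p[s_it_i,z_j]\to A$. In particular, it is ind-\'etale modulo every power of $p$.

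Thus $\Omega_{\cA/\Z_p[t]}$ is free on the $dx_i$. It equals $\cA\otimes_A\Omega_A$, where the weight zero part $\Omega_A$ is the usual module of logarithmic differentials. This has a basis consisting of the $\dlog q_i=ds_i/s_i$ and the $dz_j$. For homogeneous $b\in\cA$ we have
\begin{equation}\label{eq:xi}
\tfrac1p\,d\varphi(b)=b^{p-1}db+d\theta(b),
\end{equation}
so there is an $A$-linear map $\xi=d\varphi/p\colon\varphi^*\Omega_A\to\Omega_A$.

\begin{defn}
A log $\theta$-algebra is \textbf{ordinary} if $\xi$ is an isomorphism. We write $\Log$ for the category of ordinary log $\theta$-algebras.
\end{defn}

A completed ind-\'etale extension of an object of $\Log$ is again an object of $\Log$, with the unique extension of $\varphi$.

Suppose that $A$ is ordinary, let $T_A$ be the dual of $\Omega_A$, and let $A\to C$ be a map of $\theta$-algebras. Define a $\varphi$-linear operator $\Phi$ on $T_A\otimes_AC=\Hom_A(\Omega_A,C)$ by
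\begin{equation}\label{eq:Phi}
(\Phi\delta)(\xi(\varphi^*\eta))=\varphi(\delta(\eta)),\qquad \eta\in\Omega_A.
\end{equation}
Its linearization is the inverse transpose of $\xi$, and so is an isomorphism.

\section{Cell presentations}\label{sec:cells}

A \emph{realization} of a log $\theta$-algebra $A$ is a flat filtered $KU$-algebra $R$, with an isomorphism $\pi_0R\cong\cA$ of graded $\theta$-algebras over $\Z_p[t]$. In this section we build a realization with one generator and one relation for each coordinate, and we use it to prove the following.

\begin{thm}\label{thm:cells}
Let $A$ be an ordinary log $\theta$-algebra.
\begin{enumerate}
\item $A$ has a realization, and any two realizations are equivalent.
\item Let $R$ be a realization, let $B$ be a flat $r$-filtered $KU$-algebra, and let $f\colon\cA\to\pi_0B$ be a map of graded $\theta$-algebras over $\Z_p[t]$. Then the space $\Map(R,B)_f$ of filtered $KU$-algebra maps inducing $f$ is nonempty, connected and $2$-truncated. There is an exact sequence, natural in $B$,
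\[ 0\to\pi_2\Map(R,B)_f\to M\xrightarrow{\Phi-1}M\to\pi_1\Map(R,B)_f\to0, \]
where $M=T_A\otimes_A\pi_0B(0)$.
\end{enumerate}
\end{thm}

\subsection{Generators and relations}

Fix coordinates on $A$. Start with the free filtered $KU$-algebra $S[t]\sma\PP(x)$, and invert the elements \eqref{eq:units}. Then extend the weight zero part along the ind-\'etale map $\Z_p[s_it_i,z_j]\to A$, using Proposition \ref{prop:facts}(3). Call the result $Q$. By McClure's theorem, $Q$ is flat and
\[ \pi_0Q=\cA[\theta^kx_i: k\ge1,\ 1\le i\le d]. \]
The inclusion $\cA\subset\pi_0Q$ is a ring map, but it does not commute with $\theta$. Let $h_i\in\cA$ be the value on $x_i$ of the operation $\theta$ \emph{of $\cA$}. The relations we want to impose are
\[ y_i=\theta(x_i)-h_i\in\pi_0Q(pw_i). \]

\begin{lem}\label{lem:profree}
The map $\cA\otimes\TT(y)\to\pi_0Q$ is an isomorphism of graded rings. In particular, $\pi_0Q$ is pro-free over $\TT(y)$.
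\end{lem}

\begin{proof}
Let $Q_k\subset\pi_0Q$ be the polynomial ring over $\cA$ on the $\theta^jx_i$ with $1\le j\le k$. We claim that $\theta$ takes homogeneous elements of $Q_k$ into $Q_{k+1}$.

The Frobenius lift of $\pi_0Q$ maps $\Z_p[t,x]$ into $Q_1$. By \'etaleness, this map has a unique extension $\cA\to Q_1$ lifting Frobenius. The same uniqueness holds with target $\pi_0Q$, so $\varphi(\cA)\subset Q_1$. Hence $\varphi(Q_k)\subset Q_{k+1}$. Since $Q_{k+1}\cap p\,\pi_0Q=pQ_{k+1}$, the claim follows.

The element $\theta(b+c)-\theta(b)-\theta(c)$ is an integral polynomial in $b$ and $c$. Induction on $k$ therefore gives
\[ \theta^ky_i\in\theta^{k+1}x_i+Q_k. \]
So modulo $p$, our map is a triangular change of polynomial generators. Both sides are complete and torsion-free, so it is an isomorphism. Finally, each weight of $\cA$ is complete and torsion-free, and thus pro-free over $\Z_p$.
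\end{proof}

Define $R$ by the following pushout of graded $KU$-algebras. It is filtered because it receives a map from $Q$.
\begin{equation}\label{eq:pushout}
\begin{tikzcd}
\PP(y)\arrow[r,"0"]\arrow[d,"\theta(x)-h"'] & KU\arrow[d]\\
Q\arrow[r] & R
\end{tikzcd}
\end{equation}

\begin{prop}\label{prop:exists}
The filtered $KU$-algebra $R$ is a realization of $A$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:profree} and the K\"unneth formula of Proposition \ref{prop:facts}(4), $R$ is even and the composite $\cA\to\pi_0Q\to\pi_0R$ is an isomorphism. In $\pi_0R$ we have $\theta(x_i)=h_i$ and $\theta(t_i)=0$. The two Frobenius lifts on $\cA$ thus agree on $\Z_p[t,x]$, and by \'etaleness they are equal.
\end{proof}

\subsection{Maps out of the cell complex}

\begin{proof}[Proof of Theorem \ref{thm:cells}]
It is enough to prove (2) for the realization \eqref{eq:pushout}. Indeed, taking $B$ to be another realization and $f$ the identity then produces an equivalence $R\to B$.

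By \eqref{eq:pushout}, there is a fiber sequence
\begin{equation}\label{eq:fiber}
\Map(R,B)_f\to\Map(Q,B)_f\to\Map(\PP(y),B)_0.
\end{equation}
The middle term consists of the maps inducing $\pi_0Q\to\cA\xrightarrow{f}\pi_0B$. By the universal properties used to build $Q$, it is one component of $\prod_i\Omega^\infty B(w_i)$. The last term is the zero component of $\prod_i\Omega^\infty B(pw_i)$. Both are connected and have no odd homotopy, so the fiber is nonempty and connected.

We compute the second map on $\pi_{2k}$ for $k\geq1$. A class in the source is a lift $Q\to B^{S^{2k}}$, and
\[ \pi_0B^{S^{2k}}=\pi_0B[\epsilon]/\epsilon^2,\qquad\varphi(\epsilon)=p^k\epsilon. \]
On the subring $\cA\subset\pi_0Q$, the lift has the form $b\mapsto f(b)+\delta(db)\epsilon$, for a weight-preserving linear map $\delta\colon\Omega_{\cA/\Z_p[t]}\to\pi_0B$. Since the $dx_i$ form a basis, this identifies $\pi_{2k}\Map(Q,B)_f$ with $\Hom_A(\Omega_A,\pi_0B(0))=M$. Matching $y_i$ with $\varphi^*dx_i$ likewise identifies $\pi_{2k}$ of the last term with $\Hom_A(\varphi^*\Omega_A,\pi_0B(0))$.

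In $\pi_0B^{S^{2k}}$ we have
\[ \theta(b+c\epsilon)=\theta(b)+\bigl(p^{k-1}\varphi(c)-b^{p-1}c\bigr)\epsilon. \]
The coefficient of $\epsilon$ in the image of $y_i=\theta(x_i)-h_i$ is therefore
\[ p^{k-1}\varphi(\delta(dx_i))-\delta(x_i^{p-1}dx_i+dh_i). \]
By \eqref{eq:xi} and \eqref{eq:Phi}, this says that the map on $\pi_{2k}$ is
\[ \delta\mapsto(p^{k-1}\Phi\delta-\delta)\circ\xi. \]
Now $\xi$ is an isomorphism, and $p^{k-1}\Phi-1$ is invertible for $k\ge2$ because $M$ is $p$-complete. The long exact sequence of \eqref{eq:fiber} gives the result.
\end{proof}

\begin{rmk}\label{rmk:intrinsic}
The inclusion $\pi_2\Map(R,B)_f\subset M$ sends a map $R\to B^{S^2}$ to the derivation it induces on $\pi_0$. It is thus independent of the coordinates.
\end{rmk}

\section{Framings}\label{sec:frames}

The groups $\pi_1$ and $\pi_2$ in Theorem \ref{thm:cells} stand in the way of a functorial choice of realization. In this section we remove them by mapping each realization to a perfect one. We then replace the multiplicative group by an arbitrary formal group of height one.

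\subsection{The perfect model}

Let $A\in\Log$. Let $\Pi=\coprod_{a\in\Z^r}\Pi_a$ be the disjoint union of the weight spaces of $A_\perf\otimes_A\cA$, regarded as a monoid under multiplication. It contains the $t_i$, so $S[\Pi]=\Sigma^\infty_+\Pi$ is a filtered ring. The submonoid $\Pi_0$ is the multiplicative monoid of $A_\perf$. There is a natural Teichm\"uller map from $S[\Pi_0]$ to the spherical Witt vectors $S_W(A_\perf)$; see Section \ref{subsec:perf}. Define
\begin{equation}\label{eq:P}
P(A)=KU\sma S_W(A_\perf)\sma_{S[\Pi_0]}S[\Pi].
\end{equation}
No choices are involved, so this is a functor $P\colon\Log\to\Filt$.

\begin{lem}\label{lem:P}
$P(A)$ is flat, and there is a natural isomorphism of graded $\theta$-algebras
\[ \pi_0P(A)\cong W(A_\perf)\otimes_A\cA. \]
In particular, $\cA$ is naturally a sub-$\theta$-algebra of $\pi_0P(A)$.
\end{lem}

\begin{proof}
The units \eqref{eq:units} give a splitting $\Pi\cong\Pi_0\times\Z^r$. So each weight of $P(A)$ is free of rank one over $KU\sma S_W(A_\perf)$. The $t_i$ are nonzerodivisors in $\pi_0P(A)$, and inverting them (without completing) identifies
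\[ \pi_0P(A)=\bigoplus_aW(A_\perf)\,[q]^{-a}t^a. \]
Here $\varphi$ is the Witt vector Frobenius in weight zero, and $\varphi(t_i)=t_i^p$. By Lemma \ref{lem:perf}, $A$ is a sub-$\theta$-algebra of $W(A_\perf)$, and $q_i$ is a unit multiple of $[q_i]$.
\end{proof}

\subsection{Rigidity}

\begin{defn}
A \textbf{framed realization} consists of an object $A\in\Log$, a flat $r$-filtered $KU$-algebra $R$, and a map $\iota\colon R\to P(A)$ of $r$-filtered $KU$-algebras that carries $\pi_0R$ isomorphically onto $\cA$. These form a full subcategory
\[ \Fr\subset\Log\times_{\Filt}\mathrm{Fun}(\Delta^1,\Filt). \]
\end{defn}

\begin{thm}\label{thm:rigid}
The forgetful functor $\Fr\to\Log$ is an equivalence of $\infty$-categories.
\end{thm}

\begin{proof}
Each $A\in \Log$ has a realization $R$ by Theorem \ref{thm:cells}(1). By part (2), the inclusion $\cA\subset\pi_0P(A)$ is induced by a map $R\to P(A)$. So the functor is essentially surjective.

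Now take two framed realizations $(A,R,\iota)$ and $(A',R',\iota')$, and a morphism $(f,e)\colon A\to A'$. The space of morphisms in $\Fr$ over $(f,e)$ is the fiber of
\[ \iota'_*\colon\Map(R,e^*R')\to\Map(R,e^*P(A')) \]
over $P(f,e)\circ\iota$. Since $\pi_0\iota'$ is injective, this is also the fiber of
\begin{equation}\label{eq:compare}
\Map(R,e^*R')_f\to\Map(R,e^*P(A'))_f.
\end{equation}
By Theorem \ref{thm:cells}, both spaces are connected and $2$-truncated. The maps on $\pi_2$ and $\pi_1$ are those induced on the kernel and cokernel of $\Phi-1$ by
\[ T_A\otimes_AA'\to T_A\otimes_AW(A'_\perf). \]
They are isomorphisms by Lemma \ref{lem:AS}. So \eqref{eq:compare} is an equivalence, and its fiber is contractible.
\end{proof}

\subsection{Formal groups of height one}\label{subsec:twist}

The group $\Gamma$ acts on $KU$ by Adams operations, and hence on $\Filt$. The functor $P$ is invariant, since \eqref{eq:P} is obtained by base change from the sphere. So $\Gamma$ acts on $\Fr$, compatibly with the trivial action on $\Log$. Taking homotopy fixed points in Theorem \ref{thm:rigid} gives
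\begin{equation}\label{eq:equivariant}
\Fr^{h\Gamma}\simeq\mathrm{Fun}(B\Gamma,\Log).
\end{equation}
In words, a $\Gamma$-action on an object of $\Log$ lifts uniquely to an action on its framed realization that is semilinear over $KU$.

Let $A\in\Log$, and let $\Gh$ be a one-dimensional formal group of height one over $\Spf A$. The isomorphisms $\Gh_m\cong\Gh$ are classified by a completed ind-\'etale $\Z_p^\times$-Galois extension $A\to V$. Then $V$ is an object of $\Log$ with an action of $\Gamma$. Let $R_V$ be the corresponding object of $\Fr^{h\Gamma}$, and define a filtered ring
\[ \cO(A,\Gh)=(R_V)^{h\Gamma}. \]
It is functorial in the pair $(A,\Gh)$.

\begin{prop}\label{prop:twist}
The filtered ring $\cO(A,\Gh)$ is even, with
\[ \pi_{2j}\cO(A,\Gh)=\omega^j\otimes_A\cA. \]
The formal group of its weight zero part is $\Gh$.
\end{prop}

\begin{proof}
The module $V/p$ is a discrete $\Z_p^\times$-module, and by Galois descent its continuous cohomology is $A/p$, in degree zero. On a discrete $p$-torsion module, the cohomology of $g^\Z$ and the continuous cohomology of $g^{\Z_p}$ are both computed by $g-1$. Hence $H^*(\Gamma,V/p)=A/p$, and by completeness $H^*(\Gamma,V)=A$.

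The universal isomorphism $\Gh_m\cong\Gh$ over $V$ identifies $\pi_{2j}R_V$ with $V\otimes_A\omega^j\otimes_A\cA$, with $\Gamma$ acting on the first factor. So the homotopy fixed point spectral sequence is concentrated on the zero line, and gives the stated groups. The same argument for the cohomology of $\mathbb{CP}^\infty$ identifies the formal group.
\end{proof}

\section{Extending Lurie's sheaf}\label{sec:lurie}

We now show that Lurie's sheaf has a natural framing on the ordinary locus. As a result, it can be glued to the rings of the previous section.

\subsection{The canonical lift}

We first recall the construction from \cite{Ell}. Let $\G_0$ be a one-dimensional $p$-divisible group over an $\F_p$-algebra $A_0$. Suppose either that
\begin{enumerate}
\item[(a)] $A_0$ is smooth and $\G_0$ is nonstationary, meaning that no nonzero tangent vector gives a trivial first-order deformation, or that
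\item[(b)] $A_0$ is perfect and $\G_0$ is connected of height one.
\end{enumerate}
Then deformations of $\G_0$ to complete adic $E_\infty$-rings are corepresented by a connective ring $R^{\mathrm{un}}(\G_0)$ \cite[Theorem 3.4.1]{Ell}. Let $R^{\mathrm{or}}(\G_0)$ be the algebra classifying orientations of the identity component of the universal deformation. In case (a), it is even and weakly periodic, and its $\pi_0$ is the classical deformation ring \cite[Theorem 6.0.3]{Ell}. In case (b), its $K(1)$-localization is the Lubin--Tate spectrum $E(A_0,\G_0)$, which is even and weakly periodic with $\pi_0=W(A_0)$ \cite[\S5]{Ell}.

Let $X$ be a smooth formal Deligne--Mumford stack over $\Z_p$. Let $\G$ be a one-dimensional $p$-divisible group on $X$ whose classifying map is formally \'etale, and let $\Gh$ be its identity component. For $\Spf A$ \'etale over $X$, case (a) applies to $\G_{A/p}$, and the classical deformation ring is $A$. Lurie's sheaf is given by
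\[ \Otop(\Spf A)=R^{\mathrm{or}}(\G_{A/p}). \]
This is the construction behind \cite[Theorem 8.1.4]{BL}; see \cite{Dav}.

On the open substack $X^\ord$ where $\Gh$ has height one, $\Otop$ is $K(1)$-local. So the structure sheaf of $X^\ord$ acquires a Frobenius lift $\varphi$, which we call the \emph{canonical Frobenius}.

\begin{prop}\label{prop:canonical}
For $\Spf A$ \'etale over $X^\ord$, there is an $E_\infty$-map
\[ \Otop(\Spf A)\to E(A_\perf,\Gh), \]
natural in $(A,\G)$. On $\pi_0$, it is the map $c\colon A\to W(A_\perf)$ classifying the split lift of $\G_{A_\perf}$. The canonical Frobenius is the unique endomorphism of $A$ that $c$ carries to the Witt vector Frobenius.
\end{prop}

\begin{proof}
Over the perfect ring $A_\perf$, the connected-\'etale sequence splits uniquely: $\G\cong\G^\circ\times\G^{\text{\'et}}$. Over $R^{\mathrm{un}}(\G^\circ)$, take the product of the universal deformation of $\G^\circ$ with the unique deformation of $\G^{\text{\'et}}$. This is a deformation of $\G_{A/p}$, so it is classified by a natural map
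\[ R^{\mathrm{un}}(\G_{A/p})\to R^{\mathrm{un}}(\G^\circ). \]
The map is compatible with identity components, so it induces a map of orientation classifiers. Localizing at $K(1)$ gives the required map, which is $c$ on $\pi_0$ by construction.

In particular, $c$ is a map of $\theta$-algebras. The only Frobenius lift on $W(A_\perf)$ is the usual one. Finally, $c$ is injective, because it is injective modulo $p$.
\end{proof}

\begin{cor}\label{cor:compare}
Suppose in addition that $(A,\varphi)$, with $r=0$, is an ordinary log $\theta$-algebra. Then there is an equivalence $\Otop(\Spf A)\simeq\cO(A,\Gh)$, natural in $(A,\G)$ and compatible with the identifications of $\pi_0$ and of the formal group.
\end{cor}

\begin{proof}
Write $O=\Otop(\Spf A)$ and $E=E(A_\perf,\Gh)$. By Landweber exactness of $KU$, the algebra $KU\sma O$ is flat with $\pi_0=V$, and the Adams operations induce the Galois action. Similarly, $KU\sma E$ is flat with $\pi_0=V\otimes_AW(A_\perf)=W(V_\perf)$. The universal property of spherical Witt vectors gives a natural $\Gamma$-equivariant equivalence
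\[ P(V)=KU\sma S_W(V_\perf)\xrightarrow{\ \sim\ }KU\sma E. \]
Proposition \ref{prop:canonical} now provides a $\Gamma$-equivariant map $KU\sma O\to P(V)$. On $\pi_0$ it is a $\theta$-algebra map lifting $V/p\to V_\perf$, so by Lemma \ref{lem:perf} it is the standard inclusion. Thus $KU\sma O$ is an object of $\Fr^{h\Gamma}$ lying over $V$, and \eqref{eq:equivariant} identifies it naturally with $R_V$. The map $O\to(KU\sma O)^{h\Gamma}$ is an equivalence by Proposition \ref{prop:twist}.
\end{proof}

\subsection{Gluing}

\begin{defn}\label{defn:family}
An \textbf{ordinary degeneration} consists of a smooth formal Deligne--Mumford stack $\Xb$ over $\Z_p$, a relative normal crossings divisor $D$ with smooth components $D_1,\dots,D_r$, a one-dimensional formal group $\Gh$ on $\Xb$, and a $p$-divisible group $\G$ on $X=\Xb-D$ with identity component $\Gh|_X$. We require that
\begin{enumerate}
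\item the classifying map of $\G$ is formally \'etale;
\item $D$ lies in the open substack $\Xb{}^\ord$ where $\Gh$ has height one;
\item the canonical Frobenius extends to the structure sheaf of $\Xb{}^\ord$, with $\varphi^*D_i=pD_i$, and $d\varphi/p$ is an isomorphism on logarithmic differentials.
\end{enumerate}
A morphism is a map $\Xb{}'\to\Xb$ taking $X'$ into $X$, together with compatible identifications of $\Gh'$ and $\G'$ with the pullbacks of $\Gh$ and $\G$.
\end{defn}

\begin{thm}\label{thm:extend}
An ordinary degeneration carries a functorial sheaf $\Obar$ of even $r$-filtered rings, with $\pi_{2j}\Obar(a)=\omega^j(a\cdot D)$. Its weight zero part has formal group $\Gh$, and restricts to $\Otop$ on $X$.
\end{thm}

\begin{proof}
Call an affine $\Spf A$, \'etale over $\Xb{}^\ord$, \emph{small} if it admits coordinates. Small affines cover $\Xb{}^\ord$, and an affine \'etale over a small one is small. By condition (3), each small affine is an object of $\Log$. So we have a presheaf
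\[ \Spf A\mapsto\cO(A,\Gh) \]
on small affines. By Proposition \ref{prop:twist}, its homotopy groups are the sections of line bundles. It therefore satisfies \'etale descent, and extends uniquely to a sheaf on $\Xb{}^\ord$.

Over $X^\ord$ the $t_i$ are invertible. There, the morphism in $\Log$ given by $0\to\N^r$ identifies this sheaf with the one obtained by taking $r=0$. By Corollary \ref{cor:compare}, that sheaf is $\Otop$. By condition (2), the open substacks $X$ and $\Xb{}^\ord$ cover $\Xb$, and their intersection is $X^\ord$. We define $\Obar$ by gluing.

A morphism of ordinary degenerations commutes with $\varphi$ on the interior, by naturality of $\Otop$, and so everywhere by density. Pulling back divisors defines a homomorphism $e\colon\N^r\to\N^{r'}$, compatibly with composition. Thus we get morphisms in $\Log$ on small affines. The two sheaves being glued and the equivalence between them are all functorial, so $\Obar$ is functorial too.
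\end{proof}

\section{Compactified \texorpdfstring{$\TAF$}{TAF}}\label{sec:taf}

We return to the notation of the introduction. The stack $\Sh_K$ over $\Z_p$ classifies abelian schemes $Y$ of dimension $n$, with an action of $\cO_F$, a compatible prime-to-$p$ polarization $\lambda$, and a level $K$ structure, such that $\G=Y[u^\infty]$ has dimension one. The polarization identifies $Y[\bar u^\infty]$ with the dual of $\G$.

We use the following properties of the toroidal compactification $\Shb_K$. They are the specialization to signature $(1,n-1)$ of \cite[Theorem 6.4.1.1 and \S6.4.3]{Lan}. For an explicit description of the boundary in this signature, see also \cite[\S2]{How}.
\begin{enumerate}
\item[(T1)] $\Shb_K$ is a smooth proper Deligne--Mumford stack over $\Z_p$, and is an algebraic space if $K$ is neat. The boundary $D$ is a smooth relative divisor. The universal $Y$ extends to a semi-abelian scheme with $\cO_F$-action. At each point of $D$, the character group of its toric part has rank one over $\cO_F$.
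\item[(T2)] Let $Z$ be a normal noetherian scheme. A map from a dense open subscheme of $Z$ to $\Sh_K$ extends to $Z\to\Shb_K$ if the abelian scheme it classifies extends to a semi-abelian scheme over $Z$. That semi-abelian scheme is then the pullback of $Y$. (In general there is also a condition on cones. It is empty here, as the only nonzero cones are rays.)
\item[(T3)] Each component of $D_{\overline\F_p}$ has a finite \'etale cover by an abelian variety of dimension $n-2$, on which the conormal bundle of $D$ is ample. This abelian variety is isogenous to the abelian part of $Y$ along the component.
\item[(T4)] Changes of level and prime-to-$p$ Hecke maps extend to the compactifications, together with the prime-to-$p$ quasi-isogenies between the universal semi-abelian schemes.
\end{enumerate}

\begin{prop}\label{prop:shimura}
The data $(\Xb_K,D,\Gh,\G)$ form an ordinary degeneration. The abelian varieties in \textup{(T3)} are ordinary.
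\end{prop}

\begin{proof}
Condition (1) of Definition \ref{defn:family} follows from the Serre--Tate theorem, as in \cite{BL}.

At a geometric point of $D$ in characteristic $p$, the $u$-part of the Lie algebra of the toric part has rank one. So $\Gh$ is a summand of a formal torus, which proves condition (2). It also follows that the $u$-divisible group of the abelian part is \'etale. By duality, the abelian part is ordinary, and hence so are the abelian varieties in (T3). The same duality shows that $Y$ is ordinary at the points of $X_K^\ord$. Thus the entire formal group $\widehat Y$ is of multiplicative type over $\Xb{}_K^\ord$.

For condition (3), we use the classical quotient by the canonical subgroup. Let $\Spf A$ be \'etale over $\Xb{}_K^\ord$. Working locally, we may assume that it is the completion of an affine scheme \'etale over $\Shb_K$, and that $D$ has an equation $q$ on it. The ring $A$ is regular. The group $\widehat Y[p]$ algebraizes to a finite flat subgroup $H\subset Y_A$ of multiplicative type, which lifts the kernel of Frobenius. The quotient $Y_A/H$ is a semi-abelian scheme with $\cO_F$-action. Away from $D$ it inherits a level structure. Since $H$ is maximal isotropic in $Y[p]$ there, it also inherits a prime-to-$p$ polarization, whose pullback is $p\lambda$.

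By (T2), this quotient is classified by a map $\Spec A\to\Shb_K$. Modulo $p$, that map is Frobenius away from $D$, and hence everywhere. By \'etaleness, it comes from a unique Frobenius lift $\varphi\colon A\to A$. Dividing a split lift by $H$ gives the split lift of the Frobenius twist. So by Proposition \ref{prop:canonical}, $\varphi$ extends the canonical Frobenius. In particular, these local maps agree on overlaps.

The quotient $Y_A/H$ fails to be abelian exactly where $Y_A$ does. So $\varphi(q)$ and $q$ have the same zero set in $\Spec A$. Every component of that set meets the special fiber, and $\varphi(q)\equiv q^p$ mod $p$, so all multiplicities equal $p$. That is, $\varphi(q)=q^pv$ for a unit $v\equiv1$ mod $p$.

It remains to show that $\xi=d\varphi/p$ is invertible, which can be checked at geometric points of the special fiber. At an interior point, $\varphi$ raises the Serre--Tate coordinates to their $p$th powers \cite{Katz81}. So $\xi$ fixes their logarithmic differentials, and these form a basis.

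Along the boundary, $\xi$ is compatible with the residue sequence
\[ 0\to\Omega^1_D\to\Omega^1_{\Xb_K}(\log D)|_D\to\cO_D\to0. \]
It is an isomorphism on the quotient, since $\dlog q+\frac1p\dlog v$ has residue $1$. On $\Omega^1_D$, formula \eqref{eq:xi} shows that $\xi$ lifts the inverse Cartier operator modulo $p$. Hence $\det\xi$ is nonzero on every component of $D_{\overline\F_p}$. It is a section of a power of the canonical bundle, so on the abelian varieties of (T3) it is a nonzero constant. Thus it vanishes nowhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Apply Theorem \ref{thm:extend} to Proposition \ref{prop:shimura}. By (T4), changes of level and Hecke maps are morphisms of ordinary degenerations. So is multiplication by an element of $\Z_p^\times$ on $\G$ and $\Gh$, over the identity of $\Xb_K$.
\end{proof}

\begin{cor}\label{cor:finite}
The fiber of $\Taf(K)\to\TAF(K)$ is $K(1)$-local. If $K$ is neat, there is a strongly convergent spectral sequence
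\[ H^s(\Shb_K,\omega^j)\Rightarrow\pi_{2j-s}\Taf(K), \]
concentrated in $0\le s\le n-1$, and each homotopy group of $\Taf(K)$ is a finitely generated $\Z_p$-module.
\end{cor}

\begin{proof}
The fiber is also the fiber of the restriction map from $\Xb{}_K^\ord$ to $X_K^\ord$, and the sections over both are $K(1)$-local. The spectral sequence is the descent spectral sequence. Since $\Shb_K$ is a proper algebraic space of relative dimension $n-1$, its coherent cohomology agrees with that of $\Xb_K$, is finitely generated, and vanishes above degree $n-1$.
\end{proof}

\section{Uniqueness of the extension}\label{sec:unique}

In this section we prove Theorem \ref{thmB}. We first use Theorem \ref{thm:cells} to express the space of filtered extensions in terms of cohomology with supports in the boundary. We then compute that cohomology from the negativity of the normal bundle.

\subsection{The space of extensions}

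Let $U$ be the special fiber of $\Xb{}_K^\ord$; in this section, $D$ denotes its boundary divisor. We use the pro-\'etale topology on $U$ \cite{BS}. It has a basis consisting of the affines $\Spec A/p$, where $A$ is a completed ind-\'etale extension of the ring of a small affine. Each such $A$ is an object of $\Log$.

Over the extension $V$ of Section \ref{subsec:twist}, the bundle $\omega$ has a canonical generator, on which $\Z_p^\times$ acts by scalars. Declaring it to be fixed defines a $\varphi$-linear operator on $V\otimes_A\omega$, and this descends to $\omega$. Together with \eqref{eq:Phi}, it gives an operator $\Phi$ on $T_A\otimes_A\omega$ whose linearization is invertible. Define a sheaf $\cL$ by
\[ \cL(A)=\ker(\Phi-1\colon T_A\otimes_A\omega\to T_A\otimes_A\omega). \]
Pro-\'etale locally, a module with such an operator has a basis of fixed vectors \cite[Proposition 4.1.1]{Katz73}, and $\varphi-1$ is surjective. So there is an exact sequence of sheaves
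\begin{equation}\label{eq:L}
0\to\cL\to T\otimes\omega\xrightarrow{\Phi-1}T\otimes\omega\to0.
\end{equation}

\begin{prop}\label{prop:space}
The space of filtered extensions, based at $\Obar$, has $\pi_i\cong H^{3-i}_D(U,\cL)$ for $i\geq 0$, and all of its components are equivalent.
\end{prop}

\begin{proof}
For $A$ in the basis above, let $\Real(A)$ be the space of even, weakly periodic filtered rings $O$, equipped with an isomorphism of the formal group with $\Gh$ over an isomorphism of graded $\theta$-algebras $\pi_0O\cong\cA$. By Proposition \ref{prop:facts}(3), this is functorial for ind-\'etale maps. By faithfully flat descent, it is a sheaf. It has a global section, namely $\cO(A,\Gh)$.

In any filtered extension, the Frobenius lift on $\pi_0$ over the ordinary locus is $\varphi$, because this holds on the dense interior. Since $X_K$ and $\Xb{}_K^\ord$ cover $\Xb_K$, the space of filtered extensions is the fiber of
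\[ \Real(U)\to\Real(U-D) \]
over the base point. So it suffices to show that $\Real$ is the Eilenberg--Mac~Lane sheaf $K(\cL,3)$.

Let $\Real_{KU}(V)$ be the space of realizations of $V$ in the sense of Section \ref{sec:cells}. The constructions $O\mapsto KU\sma O$ and $R\mapsto R^{h\Gamma}$ give an equivalence
\[ \Real(A)\simeq\Real_{KU}(V)^{h\Gamma}. \]
Indeed, the unit and counit are isomorphisms on homotopy, by the calculations in Proposition \ref{prop:twist} and Corollary \ref{cor:compare}. By Theorem \ref{thm:cells}, the space $\Real_{KU}(V)$ is simply connected and $3$-truncated. Its groups $\pi_3$ and $\pi_2$ are the kernel and cokernel of $\Phi-1$ on
\[ T_A\otimes_A\pi_2R_V(0)=T_A\otimes_A\omega\otimes_AV. \]
Hence $\Real(A)$ is $3$-truncated, and by Remark \ref{rmk:intrinsic} there is a natural isomorphism $\pi_3\Real(A)\cong\cL(A)$.

Now suppose that $A/p$ is w-contractible, so that all of its pro-\'etale covers split. Such objects cover $U$. Then $V\cong\Cts(\Z_p^\times,A)$. The operator $\Phi-1$ on $T_A\otimes_A\omega\otimes_AV$ is surjective modulo $p$, and hence surjective. Its kernel is $\Cts(\Z_p^\times,\cL(A))$. As in Proposition \ref{prop:twist}, the $\Gamma$-cohomology of this module is $\cL(A)$, in degree zero. So $\Real(A)\simeq K(\cL(A),3)$. Thus $\Real$ is a pointed truncated sheaf whose only nontrivial homotopy sheaf is $\pi_3=\cL$, as required.
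\end{proof}

\subsection{Cohomology with supports in the boundary}

\begin{lem}\label{lem:vanish}
Let $\cE$ be a vector bundle of positive rank on $U$, with a $p$-linear operator $\Phi$ whose linearization is invertible.
\begin{enumerate}
\item $H^i_D(U,\cE)=0$ for $i<n-1$, and $\Phi-1$ is injective on $H^{n-1}_D(U,\cE)$.
\item If $K$ is neat, then $H^i_D(U,\cE)=0$ for $i>n-1$. Moreover, $H^{n-1}_D(U,\cE)$ is infinite, and $\Phi-1$ is not surjective on it.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N$ be the normal bundle of $D$. We have
\[ H^i_D(U,\cE)=\varinjlim_kH^{i-1}(U,\cE(kD)/\cE), \]
and $\cE(kD)/\cE$ is filtered with quotients $\cE\otimes N^l$ on $D$, for $1\le l\le k$.

The bundle $\cE$ has a basis of $\Phi$-fixed sections on a finite \'etale cover. Connected finite \'etale covers of ordinary abelian varieties are ordinary abelian varieties. So by (T3), each component of $D_{\overline\F_p}$ has a finite Galois cover $D'$ which is an ordinary abelian variety, and on which $\cE$ has a fixed basis. For $l\geq1$ the bundle $N^l$ is anti-ample on $D'$, so its cohomology is nonzero in degree $n-2$ and in no other degree \cite[\S16]{Mum}. By the Hochschild--Serre spectral sequence,
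\[ H^j(D,\cE\otimes N^l)=0\quad\text{for }j<n-2, \]
and $H^{n-2}(D,\cE\otimes N^l)$ embeds in the sum of the groups $H^{n-2}(D',\cE\otimes N^l)$.

This proves the vanishing in (1). It also shows that $H^{n-1}_D(U,\cE)$ is the increasing union of the subgroups
\[ F_k=H^{n-2}(U,\cE(kD)/\cE),\qquad\text{with }F_0=0\text{ and }F_k/F_{k-1}\subset H^{n-2}(D,\cE\otimes N^k). \]
The operator $\Phi$ takes $F_k$ to $F_{pk}$. On $D'$, the induced map on leading terms is a sum of copies of the Frobenius map
\[ H^{n-2}(D',N^k)\to H^{n-2}(D',N^{pk}). \]
This is injective, because an ordinary abelian variety is Frobenius split \cite{MS}. So if a class has filtration exactly $k\ge1$, its image under $\Phi-1$ has filtration exactly $pk$. This finishes the proof of (1).

If $K$ is neat, then $D$ is an algebraic space of dimension $n-2$, so it has no cohomology above that degree. This gives the vanishing in (2), and shows that $F_k/F_{k-1}$ is all of $H^{n-2}(D,\cE\otimes N^k)$. These groups are nonzero, since Euler characteristics are multiplicative in finite \'etale covers. Finally, a nonzero class in $F_1$ cannot be in the image of $\Phi-1$.
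\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By \eqref{eq:L}, the complex $R\Gamma_D(U,\cL)$ is derived $p$-complete. Its reduction modulo $p$ is the fiber of $\Phi-1$ on $R\Gamma_D(U,\cE)$, where $\cE=(T\otimes\omega)/p$. By Lemma \ref{lem:vanish}(1), this fiber has no cohomology below degree $n$. Hence
\[ H^i_D(U,\cL)=0\quad\text{for }i<n. \]
By Proposition \ref{prop:space}, the space of filtered extensions is therefore contractible if $n\ge4$, discrete if $n=3$, and $1$-truncated if $n=2$.

If $K$ is neat, then by Lemma \ref{lem:vanish}(2) the reduction modulo $p$ is nonzero and concentrated in degree $n$. So $R\Gamma_D(U,\cL)$ is a nonzero torsion-free group in degree $n$. This shows that there are infinitely many extensions for $n=3$, and that the space is connected for $n=2$ at neat level.
\end{proof}

\begin{rmk}[The case $n=2$]\label{rmk:n2}
The last sentence of Theorem \ref{thmB} is asserted \emph{only for neat $K$}, like the clause before it. At other levels the proof shows only that the components are indexed by $H^3_D(U,\cL)$, and this group can receive contributions from automorphisms of order $p$ at the cusps. Contractibility for $n\ge4$ and discreteness for $n=3$ hold at every level.
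\end{rmk}

\begin{rmk}\label{rmk:infinite}
Let $K$ be neat. By Lemma \ref{lem:vanish}, the groups $H^*_D(U,\omega^j)$ are infinite and concentrated in one degree. So the fiber of $\Taf(K)/p\to\TAF(K)/p$ has infinite homotopy groups. Together with Corollary \ref{cor:finite}, this shows that the homotopy groups of $\TAF(K)$ are not all finitely generated over $\Z_p$.
\end{rmk}

\appendix

\section{\texorpdfstring{$\theta$}{Theta}-algebras and perfections}

Here we record the standard facts about $KU$-algebras used above, and prove two lemmas about perfections.

\subsection{\texorpdfstring{$KU$}{KU}-algebras and \texorpdfstring{$\theta$}{theta}-algebras}

A graded module is \emph{pro-free} if it is the completion of a free graded module.

\begin{prop}\label{prop:facts}
Let $B$ be a graded $KU$-algebra.
\begin{enumerate}
\item \textup{(\cite[Chapter IX]{BMMS}, \cite{Hop})} The ring $\pi_0B$ is naturally a $\theta$-algebra, with $\theta$ multiplying weights by $p$. The operation $\theta$ vanishes on elements coming from a discrete commutative monoid. On $KU^0(S^{2k})=\Z_p[\epsilon]/\epsilon^2$, one has $\varphi(\epsilon)=p^k\epsilon$.
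\item \textup{(McClure; see \cite[Appendix A]{CV})} One has $\pi_*\PP(x)=KU_*\otimes\TT(x)$, and $\TT(x)$ is the polynomial ring on the $\theta^kx_i$ for $k\ge0$.
\item \textup{(\cite[\S7.5]{HA})} Let $O$ be an even $E_\infty$-ring with torsion-free homotopy. Every ind-\'etale $\pi_0O/p$-algebra lifts uniquely to a completed ind-\'etale $O$-algebra $O'$. If $O''$ is an $O$-algebra with $\pi_0O''$ torsion-free, then the space of $O$-algebra maps $O'\to O''$ is the set of $\pi_0O$-algebra maps $\pi_0O'\to\pi_0O''$.
\item \textup{(\cite[\S2.2]{CV})} If $M$ and $M'$ are $B$-modules and $\pi_*M$ is pro-free over $\pi_*B$, then $\pi_*(M\sma_BM')=\pi_*M\otimes_{\pi_*B}\pi_*M'$.
\end{enumerate}
\end{prop}

The references treat the ungraded case. For (1) and (2), one adds that the $m$th extended power of a spectrum of weight $a$ has weight $ma$. For (4), a pro-free module is a wedge of shifts of $B$, just as in the ungraded case. Part (3) follows from the statement for \'etale maps by taking filtered colimits and completing. We apply it to a graded ring by extending the weight zero part and changing base.

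\subsection{Perfections}\label{subsec:perf}

Let $k$ be a perfect $\F_p$-algebra. The \emph{spherical Witt vectors} $S_W(k)$ form the unique connective $p$-complete $E_\infty$-ring whose $\F_p$-homology is $k$, in degree zero. For a $p$-complete $E_\infty$-ring $B$, the space of maps $S_W(k)\to B$ is the set of ring maps $k\to\pi_0B/p$ \cite[Example 5.2.7]{Ell}. The algebra $KU\sma S_W(k)$ is flat, with $\pi_0=W(k)$.

If $\Pi_0$ is the multiplicative monoid of $k$, then $\F_p[\Pi_0]$ is perfect, so $S[\Pi_0]=S_W(\F_p[\Pi_0])$. The map $\F_p[\Pi_0]\to k$ therefore lifts naturally to a map $S[\Pi_0]\to S_W(k)$. On $\pi_0$, it sends each element to its Teichm\"uller representative.

\begin{lem}\label{lem:perf}
Let $A$ be a log $\theta$-algebra. There is a unique $\theta$-algebra map $A\to W(A_\perf)$ lifting $A/p\to A_\perf$. It is injective, and it takes $q_i$ to a unit multiple of $[q_i]$.
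\end{lem}

\begin{proof}
Existence and uniqueness hold because $W$ is right adjoint to the forgetful functor from $\theta$-algebras to rings. Since $A/p$ is reduced, the map is injective modulo $p$, and hence injective. Write $q=q_i$ and $\varphi(q)=q^pv$, with $v\equiv1$ mod $p$. In $W(A_\perf)$ we have
\[ [q]=\lim_{k\to\infty}\varphi^{-k}(q)^{p^k}=q\prod_{j\ge1}\varphi^{-j}(v)^{-p^{j-1}}, \]
and the product converges to a unit.
\end{proof}

\begin{lem}\label{lem:AS}
Let $A$ be a log $\theta$-algebra. Let $M$ be a finite free $A$-module with a $\varphi$-linear operator $\Phi$ whose linearization is invertible. Then $M\to M\otimes_AW(A_\perf)$ induces isomorphisms on the kernel and the cokernel of $\Phi-1$.
\end{lem}

\begin{proof}
We must show that a map of two-term complexes is a quasi-isomorphism. The terms are complete and torsion-free, so we can check this modulo $p$. The linearization of $\Phi^k$ identifies $(\varphi^k)^*M$ with $M$. Under these identifications,
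\[ M\otimes_AA_\perf=\varinjlim\bigl(M/p\xrightarrow{\Phi}M/p\xrightarrow{\Phi}\cdots\bigr), \]
compatibly with $\Phi$. Filtered colimits are exact, and $\Phi$ acts as the identity on the kernel and the cokernel of $\Phi-1$. So passing to the colimit changes neither.
\end{proof}

\end{document}
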